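\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem*{theor}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{$C^1$ actions of Higman's group on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $h$ be $C^1$ diffeomorphisms of a closed surface with $hfh^{-1}=f^n$, $n\geq 2$, and suppose that some power of $h$ is isotopic to the identity. We prove that if $f$ has infinite order, then the derivatives of the iterates of $h$ or of $h^{-1}$ grow exponentially, at rate at least $\frac13\log n$. We assume neither closeness to the identity, nor an invariant area, nor any modulus of continuity for the derivatives.

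We deduce that Higman's group has no non-trivial $C^1$ action on a compact surface, although it acts faithfully on every surface by bi-Lipschitz homeomorphisms. We also deduce that every $C^1$ action of the Baumslag--Gersten group on a closed surface has cyclic image.
\end{abstract}

\maketitle

\section{Introduction and statements}

A basic problem on transformation groups is to decide which algebraic relations are compatible with differentiability. A good test is the relation
\begin{equation}\label{BS}
hfh^{-1}=f^n,\qquad n\geq 2,
\end{equation}
which defines the Baumslag--Solitar group $BS(1,n)$. In the affine model $f(x)=x+1$, $h(x)=nx$, the map $h$ expands by the factor $n$. One may ask whether some expansion is unavoidable.

In dimension one it is. Bonatti, Monteverde, Navas and Rivas \cite{BMNR} proved that in a faithful $C^1$ action on the interval, $h$ has a hyperbolic fixed point; see \cite{GL1} for the circle. In higher dimension, McCarthy \cite{Mc} proved that an action on a compact manifold is not faithful if \emph{both} generators are $C^1$-close to the identity. This was extended to other semidirect products in \cite{BKKT}. On surfaces, Guelman and Liousse located the minimal sets of the action among the periodic points of $f$ \cite{GL2}, and studied the case where $h$ has unstable manifolds at these points \cite{GL3}.

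The question is most pressing for groups in which \eqref{BS} is iterated, since there $h$ is itself conjugate to a proper power and so cannot expand. The best known example is \emph{Higman's group} \cite{Hi}, the case $k=4$ of
$$H_k=\langle\, a_i,\ i\in\ZZ/k\ZZ \mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2\,\rangle,\qquad k\geq 4 .$$
It is infinite and torsion-free, and has no non-trivial finite quotient. Another is the \emph{Baumslag--Gersten group} \cite{Ba}
$$BG=\langle\, a,t\mid (tat^{-1})\,a\,(tat^{-1})^{-1}=a^2\,\rangle .$$

Rivas and Triestino \cite{RT} proved that $H_4$ acts faithfully on the line by homeomorphisms, and that all its $C^1$ actions on the line or the circle are trivial. To our knowledge, whether $H_4$ can act non-trivially by $C^1$ diffeomorphisms on a compact manifold has remained open in every dimension greater than one. We settle the case of surfaces.

\begin{defi}
Let $\varphi$ be a $C^1$ diffeomorphism of a closed Riemannian manifold, and let $\|D\varphi\|=\max_x\|D\varphi(x)\|$. The {\bf growth rate} of $\varphi$ is
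$$\chi(\varphi)=\lim_{k\to+\infty}\frac1k\log\|D\varphi^k\| .$$
\end{defi}

Our main result is the following.

\begin{theo}\label{main}
Let $S$ be a closed connected surface and let $f,h\in\Diff^1(S)$ satisfy \eqref{BS}. Suppose that some positive power of $h$ is isotopic to the identity. If $f$ has infinite order, then
$$2\chi(h)+\chi(h^{-1})\geq\log n .$$
\end{theo}

For instance, $f$ has finite order as soon as $h$ is $C^1$-close to an isometry. In contrast with \cite{Mc}, nothing is required of $f$. The bound is optimal up to a factor $3$ (see Section \ref{examples}).

\begin{coro}\label{tower}
Let $a,b,c$ be $C^1$ diffeomorphisms of a closed connected surface such that $bab^{-1}=a^n$ and $cbc^{-1}=b^m$, with $n,m\geq2$. Then $a$ has finite order.
\end{coro}

\begin{coro}\label{higman}
Every action of $H_k$ by $C^1$ diffeomorphisms on a compact connected surface, with or without boundary, is trivial.
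\end{coro}

\begin{coro}\label{gersten}
In every action of $BG$ by $C^1$ diffeomorphisms on a closed connected surface, the generator $a$ acts trivially. Hence the image is cyclic.
\end{coro}

In Corollary \ref{higman}, $C^1$ cannot be weakened to bi-Lipschitz (see Section \ref{examples}).

Theorem \ref{main} follows from a statement that holds in every dimension.

\begin{theo}\label{general}
Let $M$ be a closed connected manifold and let $g,h\in\Diff^1(M)$ satisfy $hgh^{-1}=g^n$, $n\geq 2$. Suppose that:
\begin{enumerate}
\item $h(\Fix(g))=\Fix(g)$;
\item $Dg(z)$ is unipotent for every $z\in\Fix(g)$;
\item every non-empty compact $g$-invariant set meets $\Fix(g)$.
\end{enumerate}
If $2\chi(h)+\chi(h^{-1})<\log n$, then $g=\id$.
\end{theo}

The idea is as follows. Near $\Fix(g)$, the map $g^n$ moves points about $n$ times as far as $g$ does. This is the estimate, going back to Bonatti \cite{Bo}, that is used in \cite{Mc,BKKT,GL3}. If $h$ expands slowly, it makes $\Fix(g)$ an attractor of $h$. When the action is not close to the identity, this alone is no contradiction. The new point is that the basin of this attractor is also invariant under $g$. By (3) the basin is then the whole manifold, which forces $g=\id$.

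\begin{rem}
We do not settle the problem in dimension three or more. There, hypothesis (3) can fail for every power of $f$ (see Section \ref{examples}).
\end{rem}

The following questions remain.
\begin{enumerate}
\item Does $H_4$ act non-trivially by $C^1$ diffeomorphisms on some compact manifold of dimension at least three?
\item Can the conclusion of Theorem \ref{main} be improved to $\chi(h)\geq \log n$, and can the hypothesis on the isotopy class of $h$ be removed?
\end{enumerate}

Section \ref{prelim} collects notation and the results that we quote. Section \ref{examples} gives examples. In Section \ref{periodic} we show that, on a surface, a power of $f$ satisfies the three hypotheses of Theorem \ref{general}. That theorem is proved in Section \ref{contraction}. Theorem \ref{main} and the corollaries are proved in Section \ref{proofs}.

\section{Definitions and notation}\label{prelim}

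\subsection{Growth of derivatives}
The number $\|D\varphi\|$ is a Lipschitz constant for $\varphi$. The limit $\chi(\varphi)$ exists by submultiplicativity, and $0\leq\chi(\varphi)\leq\log\|D\varphi\|$. It does not depend on the metric, it is invariant under $C^1$ conjugacy, and $\chi(\varphi^r)=r\chi(\varphi)$ for $r\geq1$.

We write $\Fix$ and $\Per$ for the sets of fixed and periodic points. For a closed surface $S$, we write $\Diff^1_0(S)$ for the identity component of $\Diff^1(S)$. It consists of the $C^1$ diffeomorphisms isotopic to the identity, and it is generated by any of its neighbourhoods of the identity.

\subsection{Consequences of the relation}
If $f,h$ satisfy \eqref{BS}, then
$$h^kf^ph^{-k}=f^{pn^k}\qquad(k\geq 0,\ p\in\ZZ).$$
So we may replace $f$ by any of its powers, and $(h,n)$ by $(h^k,n^k)$. We also have $h(\Fix(f))=\Fix(f^n)$ and $h(\Per(f))=\Per(f)$.

Every non-trivial normal subgroup of $BS(1,n)$ contains a non-trivial power of the generator corresponding to $f$. Hence the action is faithful exactly when $f$ has infinite order.

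\begin{lemm}\label{basic}
Let $f,h$ be $C^1$ diffeomorphisms of a closed manifold satisfying \eqref{BS}. Then:
\begin{enumerate}
\item $\chi(f)=\chi(f^{-1})=0$;
\item for $z\in\Fix(f)$, all eigenvalues of $Df(z)$ have modulus one.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), $\chi(f^{\pm1})=\chi(f^{\pm n})=n\chi(f^{\pm1})$. For (2), we argue as in \cite{GL2}. The point $h^{-k}(z)$ is fixed by $f$, and $Df(h^{-k}(z))$ is conjugate to $Df(z)^{n^k}$. So the eigenvalues of $Df(z)^{\pm n^k}$ are bounded independently of $k$.
\end{proof}

We will apply the next observation twice to sets of rotation numbers. The same principle is applied to rotation sets of the torus in \cite{GL2}.

\begin{lemm}\label{affine}
If a non-empty bounded set $E\subset\RR$ is mapped into itself by $t\mapsto nt+c$, then $E=\{-c/(n-1)\}$.
\end{lemm}

\begin{proof}
Every other point has an unbounded orbit.
\end{proof}

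\subsection{Quoted results}
An element $g$ of a group is a \emph{distortion element} if it has infinite order and lies in a finitely generated subgroup in which the word length satisfies $\liminf|g^k|/k=0$. If $f,h$ satisfy \eqref{BS} and $f$ has infinite order, then every non-trivial power of $f$ is a distortion element of $\langle f,h\rangle$.

We use the following case of \cite[Theorem 1.3]{FH}.

\begin{theor}[Franks--Handel]
Let $S$ be a closed oriented surface and let $g$ be a distortion element of $\Diff^1_0(S)$. Suppose that $g$ has a fixed point, and at least three fixed points if $S$ is the sphere. Then every $g$-invariant Borel probability measure is supported in $\Fix(g)$.
\end{theor}

\begin{theor}[Guelman--Liousse \cite{GL2}]
If $f,h$ generate a faithful action of $BS(1,n)$ on $\TT^2$ by homeomorphisms, then $f$ has a periodic point.
\end{theor}

\begin{theor}[Brouwer, see \cite{Fr}]
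If an orientation-preserving homeomorphism of the plane has a non-wandering point, then it has a fixed point.
\end{theor}

\begin{theor}[Atkinson \cite{At}]
Let $g$ be an ergodic automorphism of a non-atomic probability space and let $\psi$ be an integrable function of mean zero. For every set $D$ of positive measure and every $\varepsilon>0$, there are $x\in D$ and $k\geq1$ with $g^k(x)\in D$ and $|\sum_{j<k}\psi(g^jx)|<\varepsilon$.
\end{theor}

\section{Examples}\label{examples}

\subsection{The size of the bound}
On $\TT^2=(\RR\cup\{\infty\})\times S^1$, let $f(x,\theta)=(x+1,\theta)$ and $h(x,\theta)=(nx,\theta)$. Then $f$ has infinite order and $\chi(h)=\chi(h^{-1})=\log n$. So $\log n$ cannot be replaced in Theorem \ref{main} by any number greater than $3\log n$.

A rotation $f$ of order $n-1$ satisfies \eqref{BS} with $h=\id$. So for $n\geq3$, slow growth of $h$ does not force $f$ to be the identity.

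\subsection{Bi-Lipschitz actions}
By \cite{RT}, the group $H_4$ acts faithfully on $[0,1]$ by increasing homeomorphisms. By a theorem of Deroin, Kleptsyn and Navas \cite{DKN}, this action is conjugate to a bi-Lipschitz one. Let $H_4$ act on the second factor of an annulus $S^1\times[0,1]$ embedded in a surface, and trivially outside the annulus. This is a faithful bi-Lipschitz action on the surface.

\subsection{Dimension three}
Let $\Lambda$ be a cocompact lattice in $SL(2,\RR)$. The matrices
$$f=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad h=\begin{pmatrix}\sqrt n&0\\0&1/\sqrt n\end{pmatrix}$$
act on $SL(2,\RR)/\Lambda$ and satisfy \eqref{BS}. Since $\Lambda$ contains no non-trivial unipotent element, $f$ has no periodic point. So the results of the next section do not extend to dimension three.

\section{Periodic points of $f$ and their derivatives}\label{periodic}

In this section, $S$ is a closed connected oriented surface, $f,h\in\Diff^1_0(S)$ satisfy \eqref{BS}, and $f$ has infinite order. Our goal is the following.

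\begin{prop}\label{hyp}
Some positive power $g$ of $f$ satisfies hypotheses {\rm (1), (2)} and {\rm (3)} of Theorem \ref{general}.
\end{prop}

\subsection{Invariant measures}
Except on the sphere with at most two periodic points, the next lemma is the application of the Franks--Handel theorem made in \cite{GL2}.

\begin{lemm}\label{measures}
There is a positive power $g$ of $f$ such that every $g$-invariant probability measure is supported in $\Fix(g)$.
\end{lemm}

\begin{proof}
The map $f$ has a periodic point. This follows from the Guelman--Liousse theorem if $S=\TT^2$, and from the Lefschetz formula otherwise. So the Franks--Handel theorem applies to a power of $f$, unless $S$ is the sphere and $\Per(f)$ has one or two points.

If $\Per(f)$ is a single point, every other point is wandering by Brouwer's theorem, and we take $g=f$.

Suppose that $\Per(f)=\{p,q\}$. This set is $h$-invariant. Replacing $f,h,n$ by $f^2,h^2,n^2$, we may assume that $f$ and $h$ fix $p$ and $q$. Blow up $p$ and $q$ to their circles of tangent rays. As $f$ and $h$ are $C^1$, they extend to homeomorphisms of the closed annulus $\mathbb A=\RR/\ZZ\times[0,1]$ that preserve the orientation and each boundary circle.

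Choose lifts $F,H$ to $\RR\times[0,1]$. They commute with the deck translation $T$, and $HFH^{-1}=T^mF^n$ for some $m\in\ZZ$. Put $g=f^{n-1}$ and $G=T^mF^{n-1}$. Then $G$ is a lift of $g$ and $HGH^{-1}=G^n$.

Let $\psi:\mathbb A\to\RR$ be the horizontal displacement of $G$. For a $g$-invariant probability measure $\mu$ on $\mathbb A$, put $\rho(\mu)=\int\psi\,d\mu$. The measure $h^{-1}_*\mu$ is $g$-invariant, because $\mu$ is invariant under $g^n=hgh^{-1}$. Conjugating by $H$ changes the horizontal displacement only by a continuous coboundary, so
$$\rho(h^{-1}_*\mu)=n\rho(\mu).$$
The function $\rho$ is bounded, so it vanishes identically by Lemma \ref{affine}.

Suppose that some invariant measure on $S$ is not supported in $\{p,q\}$. Then some ergodic $g$-invariant measure $\mu$ gives full mass to the open annulus. It has no atom, since $g$ has no periodic point there. Let $x$ be a point of its support in the open annulus. Apply Atkinson's theorem to $\psi$, with $\varepsilon=1/2$ and with arbitrarily small discs $D$ about $x$. It shows that the lifts of $x$ are non-wandering for $G$. By Brouwer's theorem, $G$ has a fixed point in $\RR\times(0,1)$. This gives a third periodic point of $f$, a contradiction.
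\end{proof}

Fix $g$ as in Lemma \ref{measures} and write $Z=\Fix(g)$. Periodic orbits carry invariant measures, so $\Per(g)=Z$. In particular
$$h(Z)=\Fix(g^n)=Z .$$

\subsection{Rotation angles at the fixed points}
For $z\in Z$, the map $Dg(z)$ acts on the oriented circle of rays of $T_zS$. Let $\theta(z)\in\RR/2\pi\ZZ$ be $2\pi$ times the Poincar\'e rotation number of this action.

\begin{lemm}\label{angles}
There is an integer $Q\geq1$ such that $Q\,\theta(z)=0$ for all $z\in Z$.
\end{lemm}

\begin{proof}
The relation gives $\theta(z)=n\,\theta(h(z))$. If $Z$ is finite, then $h$ permutes it, and the lemma follows. So we assume that $Z$ is infinite. We will lift $\theta$ to a bounded real function and apply Lemma \ref{affine}.

\medskip
\noindent{\bf Step 1: an angle function.}
We define a connected space $Y$ with an action of $\Diff^1_0(S)$, and a continuous map $\Theta:Y\to\RR/2\pi\ZZ$.
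\begin{itemize}
\item If $S=\CC/\ZZ[i]$ is the torus, $Y$ is the space of tangent rays and $\Theta$ is the argument.
\item If $S=\DD/\Gamma$ is hyperbolic, $Y$ is the space of rays tangent to the Poincar\'e disc $\DD$ and $\Theta$ is the Euclidean argument. Each $\varphi\in\Diff^1_0(S)$ acts through its unique lift $\tilde\varphi$ that commutes with $\Gamma$.
\item If $S$ is the Riemann sphere, $Y$ is the space of pairs of tangent rays $(\xi,\eta)$ based at distinct points $z,y$, and
$$\Theta(\xi,\eta)=\arg\frac{\xi\,\eta}{(z-y)^2}.$$
This expression is invariant under M\"obius changes of coordinate, so it is defined on all of $Y$.
\end{itemize}

If $\varphi$ is $C^1$-close enough to the identity, then $\Theta\circ\varphi$ and $\Theta$ differ by less than $\pi/2$ on all of $Y$. For the torus this is clear. For the disc, it holds because parallel transport along a path of hyperbolic length $\ell$ changes the Euclidean argument by at most $\ell$. For the sphere, it follows from compactness when $z$ and $y$ are far apart. When they are close, rotate the sphere so that $z=0$; then each of
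$$\frac{D\varphi(z)\xi}{\xi},\qquad\frac{D\varphi(y)\eta}{\eta},\qquad\frac{\varphi(z)-\varphi(y)}{z-y}$$
is close to $1$.

Every $\varphi\in\Diff^1_0(S)$ is a finite product of such maps. So $\Theta\circ\varphi-\Theta$ has a \emph{bounded} continuous lift $c_\varphi:Y\to\RR$. Since $Y$ is connected and $hg=g^nh$, there is $m\in\ZZ$ such that
\begin{equation}\label{cocycle}
c_h\circ g+c_g=\sum_{j=0}^{n-1}c_g\circ g^j\circ h+c_h+2\pi m .
\end{equation}

\medskip
\noindent{\bf Step 2: the base points.}
Let $P$ be the set $Z$ in the case of the torus, the preimage of $Z$ in $\DD$ in the hyperbolic case, and the set of ordered pairs of distinct points of $Z$ in the case of the sphere. The map $h$ permutes $P$.

The map $g$ fixes $P$ pointwise. This needs a proof only in the hyperbolic case. Suppose that $\tilde g(p)=\gamma p$ with $\gamma\in\Gamma\setminus\{1\}$. Then $\tilde g^j(p)=\gamma^jp$, whose distance from $p$ grows linearly in $j$. But $\tilde g$ and $\tilde h$ move points a bounded distance, so $\tilde g^{n^k}=\tilde h^k\tilde g\tilde h^{-k}$ moves points by $O(k)$. This is a contradiction.

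\medskip
\noindent{\bf Step 3: conclusion.}
For $p\in P$, let $Y_p\subset Y$ be the fibre over $p$. It is a $g$-invariant circle, or a product of two circles for the sphere. On $Y_p$, the function $c_g$ is the displacement of a lift of a circle homeomorphism, or a sum of two such displacements. Hence
$$\tau(p)=\lim_{k\to\infty}\frac1k\sum_{i=0}^{k-1}c_g(g^iw)$$
exists and does not depend on $w\in Y_p$. Modulo $2\pi$, it equals $\theta(z)$ if $p$ lies over $z\in Z$, and $\theta(z)+\theta(y)$ if $p=(z,y)$ in the case of the sphere.

Average \eqref{cocycle} along the $g$-orbit of $w$. The terms involving $c_h$ telescope, and $g^jhg^i=g^{j+ni}h$. We obtain
$$\tau(p)=n\,\tau(h(p))+2\pi m .$$
So the bounded set $\tau(P)$ is mapped into itself by $t\mapsto nt+2\pi m$. By Lemma \ref{affine}, $\tau$ is equal to the constant $\tau_0=-2\pi m/(n-1)$.

In positive genus this gives $\theta\equiv\tau_0$ modulo $2\pi$. On the sphere, for distinct $z,y,y'\in Z$, we get
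$$2\theta(z)=\tau(z,y)+\tau(z,y')-\tau(y,y')=\tau_0\pmod{2\pi}.$$
In all cases $Q=2(n-1)$ works.
\end{proof}

\subsection{Proof of Proposition \ref{hyp}}
We show that $g^Q$ has the required properties. Since $\Per(g)=Z$, we have $\Fix(g^Q)=Z$, and this set is $h$-invariant. This is (1).

Let $z\in Z$. By Lemma \ref{angles}, $Dg^Q(z)$ has rotation number zero on the circle of rays, so it has a positive eigenvalue. Its eigenvalues have modulus one by Lemma \ref{basic}, and its determinant is positive. So both eigenvalues are equal to $1$. This is (2).

A non-empty compact $g^Q$-invariant set carries a $g^Q$-invariant probability measure $\mu$. The average of the measures $g^j_*\mu$, $0\leq j<Q$, is $g$-invariant, so it is supported in $Z$ by Lemma \ref{measures}. Hence so is $\mu$. This gives (3). \qed

\section{Contraction of the displacement}\label{contraction}

This section proves Theorem \ref{general}. We keep its notation and hypotheses, and we write
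$$d=\dim M,\qquad Z=\Fix(g),\qquad \delta(x)=\mathrm{dist}(x,g(x)).$$
The set $Z$ is non-empty by (3). The first lemma uses only (1) and (2).

\begin{lemm}\label{local}
There is a constant $C\geq1$ with the following property. For every $k\geq1$ there is $\eta>0$ such that
$$\delta(x)<\eta\quad\Longrightarrow\quad \delta(h^k(x))\leq \frac{C\,\|Dh^k\|}{n^k}\,\delta(x).$$
\end{lemm}

\begin{proof}
For $z\in Z$, let $N(z)$ be the nilpotent logarithm of $Dg(z)$. It is a fixed polynomial in $Dg(z)$, so it is bounded on $Z$. Put
$$C_0=\max_{z\in Z}e^{(d-1)\|N(z)\|},\qquad C=2C_0 .$$

Fix $k$ and write $H=h^k$, $m=n^k$, so that $Hg=g^mH$. For $x\in Z$, both sides of the required inequality vanish by (1). Since $M$ is compact and $Z=\{\delta=0\}$, it is enough to prove that
\begin{equation}\label{limsup}
\limsup_{i\to\infty}\frac{\delta(H(x_i))}{\delta(x_i)}\leq\frac{C_0\|DH\|}{m}
\end{equation}
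for every sequence $x_i\notin Z$ that converges to a point $z\in Z$.

Put $w=H(z)\in Z$ and $y_i=H(x_i)$. We work in normal coordinates at $z$ and at $w$. For large $i$, the points $x_i,g(x_i)$ lie in the first chart, and $y_i,g(y_i),\dots,g^m(y_i)$ lie in the second. Let
$$u_i=g(x_i)-x_i,\qquad v_i=g(y_i)-y_i .$$
Then $\delta(x_i)=(1+o(1))|u_i|$ and $\delta(y_i)=(1+o(1))|v_i|$.

We compute $g^m(y_i)-y_i$ in two ways, using that the maps are $C^1$. Here $o(1)$ denotes a linear map that tends to zero as $i\to\infty$. First,
$$g^m(y_i)-y_i=H(g(x_i))-H(x_i)=\big(DH(z)+o(1)\big)u_i .$$
Second, with $\Sigma=\sum_{j=0}^{m-1}Dg(w)^j$,
$$g^m(y_i)-y_i=\sum_{j=0}^{m-1}\big(g^j(g(y_i))-g^j(y_i)\big)=\big(\Sigma+o(1)\big)v_i .$$
All eigenvalues of $\Sigma$ are equal to $m$, so $\Sigma$ is invertible. Therefore
$$v_i=\big(\Sigma^{-1}DH(z)+o(1)\big)u_i .$$

It remains to bound $\Sigma^{-1}DH(z)$. The map $U=DH(z)^{-1}Dg(w)DH(z)$ is unipotent. Differentiating $Hg=g^mH$ at $z$ gives $U^m=Dg(z)$, so $U=\exp(N(z)/m)$. Hence
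$$\Sigma^{-1}DH(z)=\frac1m\,DH(z)\,A^{-1},\qquad\text{where } A=\frac1m\sum_{j=0}^{m-1}\exp\Big(\frac jmN(z)\Big).$$
The map $A$ is unipotent and $\|A\|\leq e^{\|N(z)\|}$. Since $\det A=1$, we have $\|A^{-1}\|\leq\|A\|^{d-1}\leq C_0$. This proves \eqref{limsup}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{general}.}
Since $2\chi(h)+\chi(h^{-1})<\log n$, we can choose $k$ such that
$$C\,\|Dh^k\|^2\,\|Dh^{-k}\|<n^k .$$
Put
$$H=h^k,\qquad L=\|DH\|\,\|DH^{-1}\|\geq1,\qquad \kappa=\frac{C\,\|DH\|}{n^k}.$$
Then $\kappa L<1$, and in particular $\kappa<1$. Let $\eta$ be given by Lemma \ref{local}, and let $V=\{\delta<\eta\}$. We have
\begin{equation}\label{contr}
\delta(H(x))\leq\kappa\,\delta(x)\qquad\text{for all }x\in V .
\end{equation}
So $H(V)\subset V$, and the basin
$$B=\bigcup_{j\geq0}H^{-j}(V)$$
is an increasing union of open sets that contains $Z$. If $x\in B$, then $\delta(H^j(x))=O(\kappa^j)$ by \eqref{contr}. Conversely, if $\delta(H^j(x))\to0$, then $x\in B$.

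\medskip
\noindent{\bf Claim.} \emph{The set $B$ is $g$-invariant.}

Let $x\in B$ and $\epsilon=\pm1$, and put $G_j=H^jg^{\epsilon}H^{-j}$. This map is a power of $g$, so it commutes with $g$. Moreover $\|DG_j\|\leq L^j\|Dg^{\epsilon}\|$. For every $y\in M$ we therefore have
$$\delta(G_j(y))=\mathrm{dist}\big(G_j(y),G_j(g(y))\big)\leq L^j\,\|Dg^\epsilon\|\,\delta(y).$$
Take $y=H^j(x)$, so that $G_j(y)=H^j(g^\epsilon(x))$. We get
$$\delta\big(H^j(g^\epsilon(x))\big)=O\big((\kappa L)^j\big)\longrightarrow0 .$$
Hence $g^\epsilon(x)\in B$, which proves the claim.

\medskip
The set $M\setminus B$ is thus compact, $g$-invariant and disjoint from $Z$. By (3) it is empty. By compactness, $M=H^{-j}(V)$ for some $j$, so $V=M$. Now \eqref{contr} holds everywhere. As $H$ is onto, it gives $\max\delta\leq\kappa\max\delta$. Hence $\delta\equiv0$, that is, $g=\id$. \qed

\section{Proofs of Theorem \ref{main} and of the corollaries}\label{proofs}

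If $S$ is not orientable, each diffeomorphism of $S$ has a unique orientation-preserving lift to the orientation cover. Taking this lift is an injective homomorphism. It preserves growth rates, and it sends maps isotopic to the identity to maps isotopic to the identity. So in the next two proofs we may assume that $S$ is oriented.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Replacing $(h,n)$ by $(h^r,n^r)$ multiplies both sides of the inequality by $r$. So we may assume that $h\in\Diff^1_0(S)$. Then $f$ and $f^n$ are isotopic, so $f^{n-1}\in\Diff^1_0(S)$. By Proposition \ref{hyp}, applied to $f^{n-1}$, some positive power $g$ of $f$ satisfies hypotheses (1), (2) and (3) of Theorem \ref{general}. Since $f$ has infinite order, $g\neq\id$. Hence $2\chi(h)+\chi(h^{-1})\geq\log n$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{tower}.}
The extended mapping class group of $S$ has no distortion element. In genus at least two this is a theorem of Farb, Lubotzky and Minsky \cite{FLM}. For the torus the group is $GL(2,\ZZ)$, which is virtually free, and for the sphere it is finite.

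The class of $b$ is conjugate to its $m$-th power, so it has finite order. That is, a power of $b$ is isotopic to the identity. By Lemma \ref{basic}, $\chi(b)=\chi(b^{-1})=0$. Theorem \ref{main}, with $f=a$ and $h=b$, shows that $a$ has finite order. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{higman}.}
We first recall Higman's argument \cite{Hi} that \emph{a quotient of $H_k$ in which every $a_i$ has finite order is trivial}. Let $q_i$ be the order of $a_i$. The relations show that $q_{i+1}$ divides $2^{q_i}-1$. Suppose that some $q_i$ is greater than $1$. Let $p$ be the least prime that divides one of these orders, say $q_{i+1}$. Then $p$ is odd. The order of $2$ modulo $p$ is greater than $1$ and divides both $q_i$ and $p-1$. So $q_i$ has a prime factor smaller than $p$, a contradiction.

Suppose that the surface is closed. Corollary \ref{tower}, applied to $a_{i+1},a_i,a_{i-1}$, shows that every generator acts with finite order. So the action is trivial.

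Suppose now that the surface has boundary. Since $H_k$ has no non-trivial finite quotient, it preserves each boundary circle $\Sigma$. The product of the action on $\Sigma$ with the trivial action on $S^1$ is a $C^1$ action on a torus. It is trivial by the closed case, so $H_k$ fixes $\Sigma$ pointwise.

Let $W\neq\emptyset$ be the closed set of global fixed points. At a point of $W$, the derivative representation is trivial, because finitely generated linear groups are residually finite. By Thurston's stability theorem \cite{Th}, a non-trivial finitely generated group of $C^1$ germs tangent to the identity has a non-trivial homomorphism to $\RR$. The group $H_k$ is perfect, so it acts trivially near each point of $W$. Hence $W$ is also open, and it is the whole surface. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{gersten}.}
Put $b=tat^{-1}$ and $c=tbt^{-1}$. Then $bab^{-1}=a^2$ and $cbc^{-1}=b^2$. By Corollary \ref{tower}, $a$ acts with some finite order $q$, and so does its conjugate $b$. Hence $q$ divides $2^q-1$. The least-prime argument above gives $q=1$. \qed

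\end{document}
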